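\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\def\End{{\rm End}}
\def\rk{{\rm rk}}
\def\Tr{{\rm Tr}}
\def\Id{{\rm Id}}
\def\ii{\mathrm{i}}
\def\db{\bar\partial}
\def\cP{\mathcal{P}}
\def\cA{\mathcal{A}}
\def\cF{\mathcal{F}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Hitchin--Kobayashi Correspondence over CR Manifolds]{The Hitchin--Kobayashi Correspondence for Vector Bundles over CR Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hitchin--Kobayashi correspondence over every compact CR manifold of finite type, with no Sasakian or other symmetry assumption. Over a compact real hypersurface with indefinite Levi form, it says that a bundle holomorphic near the hypersurface admits a Hermitian--Einstein metric along it if and only if the bundle is polystable with respect to coherent subsheaves.
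\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the theorem of Donaldson and Uhlenbeck--Yau \cite{D1,UY}, a holomorphic vector bundle over a compact K\"ahler manifold carries a Hermitian--Einstein metric exactly when it is polystable. This correspondence has been extended in many directions. The base may be any compact Hermitian manifold \cite{LY,LT} or a suitable non-compact K\"ahler manifold \cite{Si}; the bundle may carry a Higgs field \cite{Si}; polystability may be weakened to semistability, with approximate solutions in place of exact ones \cite{Ko,NZ}. In odd dimensions, Biswas and Schumacher \cite{BS} treated quasi-regular Sasakian manifolds. Baraglia and Hekmati \cite{BH} treated all Sasakian manifolds, and more generally taut Riemannian foliations with a transverse Hermitian structure.

The odd-dimensional results depend on a transversely holomorphic foliation, on whose local leaf spaces the equation is elliptic. A general CR manifold has no such foliation. Gauge theory on strictly pseudoconvex CR manifolds has been studied in \cite{Ta,Ur,BDU}, and function theory on pseudoconcave ones in \cite{HN}. To our knowledge, however, it has remained open whether a Hitchin--Kobayashi correspondence holds on CR manifolds without transverse symmetry. We show that it does.

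A Hermitian metric $g$ on the CR tangent bundle determines a vector field $T$, the trace of the Levi form. On a strictly pseudoconvex manifold with its Levi metric, $T$ is a multiple of the Reeb field. As in the Sasakian theory, we consider CR bundles equipped with a derivative along $T$, and we call them $T$-bundles. Their Hermitian--Einstein equation is subelliptic. Stability is tested on invariant CR subbundles of finite horizontal energy.

\begin{theorem}[= Theorem \ref{main}]
Let $M$ be a compact connected CR manifold of finite type, of any codimension and Levi signature, and let $E$ be a $T$-bundle over $M$. Then $E$ admits a Hermitian--Einstein metric if and only if it is polystable, and it admits approximate Hermitian--Einstein metrics if and only if it is semistable.
\end{theorem}

This covers strictly pseudoconvex manifolds with arbitrary pseudohermitian torsion, and no embeddability is assumed. If $M$ is a real hypersurface with indefinite Levi form, $g$ can be chosen so that $T=0$. The equation then involves only the CR structure of the bundle, and we show that stability takes its classical form.

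\begin{theorem}[= Theorem \ref{concave}]
Let $M$ be a compact connected real hypersurface in a complex manifold, with everywhere indefinite Levi form, and let $g$ make the Levi form trace-free. Let $E$ be a holomorphic bundle near $M$. Then $E|_M$ admits a Hermitian--Einstein metric if and only if $E$ is polystable with respect to saturated coherent subsheaves defined near $M$.
\end{theorem}

For instance, every stable bundle on projective space carries a Hermitian--Einstein metric along every such hypersurface (Corollary \ref{proj}).

We use the continuity method of \cite{UY} in the form given in \cite{LT}, and we analyse its blow-up by Simpson's argument \cite{Si}, as in \cite{NZ}. Two further steps are needed here. First, the energy gives no control in the direction $T$. We prove that the destabilizing subbundles are nevertheless invariant, by varying the background metric. Second, a hypersurface in general contains no complex curves, so the slicing arguments behind the regularity theorem of \cite{UY,Po} cannot be run on it. We first extend the subbundle off the hypersurface, using Donaldson's Dirichlet problem \cite{D2} and a Bott--Chern identity.

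Some questions remain. We identify the subbundles of finite energy with coherent sheaves only in the embedded pseudoconcave case and in the Sasakian case. A regularity theory for them on abstract CR manifolds, or in higher codimension, would be desirable. We also do not discuss moduli spaces.

\section{Setups}

A \emph{CR manifold} is a manifold $M$ with an involutive subbundle $T^{1,0}\subset TM\otimes\mathbb{C}$ of rank $n\geq1$ which meets its conjugate $T^{0,1}$ only in zero. Write $T^{1,0}\oplus T^{0,1}=H\otimes\mathbb{C}$, and call the sections of this bundle \emph{horizontal}. Throughout we assume:
\begin{itemize}
\item $M$ is compact and connected;
\item $M$ has \emph{finite type}, i.e., iterated brackets of horizontal fields span $TM$.
\end{itemize}
Fix a Hermitian metric $g$ on $T^{1,0}$ and a complement $\mathcal{N}$ of $H$ in $TM$. For a local unitary frame $Z_1,\dots,Z_n$ we can write
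\begin{equation}\label{T}
\sum_j[Z_j,\bar Z_j]=Y-\bar Y-\ii T,
\end{equation}
where $Y$ has type $(1,0)$ and $T$ is a real section of $\mathcal{N}$. The field $T$ does not depend on the frame.

\begin{definition}
A \emph{$T$-bundle} is a CR vector bundle $(E,\db_b)$ together with an operator $D_T$ which is the covariant derivative along $T$ of some connection on $E$. If $T=0$, this is just a CR vector bundle.
\end{definition}

Let $E$ be a $T$-bundle of rank $r$ with a Hermitian metric $h$. Write $D_T=\nabla_T+\Phi$ with $\nabla_T$ unitary and $\Phi$ self-adjoint, and put $D_T^*=\nabla_T-\Phi$. Choose a unitary connection $\nabla$ which equals $\db_b$ along $T^{0,1}$ and $\nabla_T$ along $T$. Its horizontal part $\nabla_H$ is unique. We abbreviate $\nabla_j=\nabla_{Z_j}$ and $\nabla_{\bar j}=\nabla_{\bar Z_j}$. The \emph{mean curvature}
\begin{equation}\label{K}
K_h=\sum_jF_\nabla(Z_j,\bar Z_j)=\sum_j[\nabla_j,\nabla_{\bar j}]-\nabla_Y+\nabla_{\bar Y}+\ii\nabla_T
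\end{equation}
is a self-adjoint endomorphism which depends only on $h$ and the $T$-bundle.

\begin{definition}
The metric $h$ is \emph{Hermitian--Einstein} if $K_h=\mu\,\Id$ for a constant $\mu$. The bundle admits \emph{approximate Hermitian--Einstein metrics} if, for some constant $\mu$, the quantity $\sup_M|K_h-\mu\,\Id|_h$ can be made arbitrarily small.
\end{definition}

On functions, define the real operator
$$P=\sum_j\bar Z_jZ_j+Y-\tfrac{\ii}{2}T=\tfrac12\sum_j(Z_j\bar Z_j+\bar Z_jZ_j)+\tfrac12(Y+\bar Y).$$
On $\End E$, define
\begin{equation}\label{cP}
\cP=\sum_j\nabla_{\bar j}\nabla_j+\nabla_Y-\tfrac{\ii}{2}D_T^*
=\sum_j\nabla_j\nabla_{\bar j}+\nabla_{\bar Y}+\tfrac{\ii}{2}D_T-[K_h,\cdot\,].
\end{equation}
The two expressions agree by \eqref{K}. Their average shows that $\cP$ involves only horizontal derivatives. We have $\Tr\,\cP u=P\,\Tr u$ and
\begin{equation}\label{prod}
P\,\Tr(uv)=\Tr(u\cP v)+\Tr(v\cP u)+\sum_j\Tr(\nabla_{\bar j}u\,\nabla_jv+\nabla_ju\,\nabla_{\bar j}v).
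\end{equation}
Replacing $h$ by $hf=h(f\cdot,\cdot)$ adds $f^{-1}\nabla_jf$ to $\nabla_j$ and $f^{-1}D_T^*f$ to $D_T^*$. Hence
\begin{align}
K_{hf}-K_h&=-\sum_j\nabla_{\bar j}(f^{-1}\nabla_jf)-f^{-1}\nabla_Yf+\tfrac{\ii}{2}f^{-1}D_T^*f\notag\\
&=f^{-1}\Big(-\cP f+\sum_j(\nabla_{\bar j}f)f^{-1}\nabla_jf\Big).\label{diff}
\end{align}
In particular $K_{e^uh}=K_h-(Pu)\Id$ for a function $u$, so $P$ is globally defined. Also $\Tr K_{hf}=\Tr K_h-P\log\det f$, and
\begin{equation}\label{trf}
P\,\Tr f=\sum_j|f^{-1/2}\nabla_jf|^2-\Tr\big(f(K_{hf}-K_h)\big).
\end{equation}

For a self-adjoint endomorphism $s$, matrix entries will always refer to an orthonormal eigenbasis of $s$, with eigenvalues $\lambda_1\leq\dots\leq\lambda_r$. Put $\psi_L(t)=(e^{Lt}-1)/t>0$ and $\psi=\psi_1$.

\begin{lemma}
For self-adjoint $s$,
\begin{equation}\label{key}
\Tr\big(s(K_{he^s}-K_h)\big)=-\tfrac12P|s|^2+\sum_{a,b}\psi(\lambda_a-\lambda_b)|(\db_bs)_{ab}|^2.
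\end{equation}
\end{lemma}

\begin{proof}
Let $\delta$ be one of $\nabla_j,\nabla_Y,D_T^*$. Then $e^{-s}\delta e^s=\int_0^1e^{-ts}(\delta s)e^{ts}dt$ has $(b,a)$ entry $\psi(\lambda_a-\lambda_b)(\delta s)_{ba}$. So $\Tr(se^{-s}\delta e^s)$ is the derivative of $\frac12|s|^2$ along the corresponding vector field. Insert this in the first line of \eqref{diff}.
\end{proof}

Let $S^{k,p}$ be the space of sections with $k$ horizontal derivatives in $L^p$, where $2\leq p<\infty$. Let $\mathcal{L}$ be an operator on sections of a vector bundle which is locally $\sum X_k^2$ plus horizontal terms of lower order, the $X_k$ being a frame of $H$. We use the following standard facts.
\begin{itemize}
\item[(a)] The inclusion $S^{1,p}\subset L^p$ is compact, $S^{1,p}\subset C^0$ for large $p$, and $\bigcap_kS^{k,p}=C^\infty$ \cite{RS}. Mollification in charts converges in $S^{1,p}$, by Friedrichs' lemma.
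\item[(b)] If $u\in S^{1,p}$ and $\mathcal{L}u\in S^{k,p}$, then $u\in S^{k+2,p}$. Moreover $\|u\|_{S^{2,p}}\leq C(\|\mathcal{L}u\|_{L^p}+\|u\|_{L^p})$. This is the estimate of \cite{RS} for $\sum X_k^2$, with the lower order terms absorbed by (a).
\item[(c)] The operator $\mathcal{L}:S^{2,p}\to L^p$ is Fredholm of index zero. Indeed, it is a compact perturbation of $-1-\nabla_H^*\nabla_H$, which is invertible by the Lax--Milgram theorem and (b).
\item[(d)] A real scalar $\mathcal{L}$ is hypoelliptic \cite{Ho}. If its zeroth order term is non-positive, it satisfies the strong maximum principle \cite{Bo}.
\end{itemize}

The measure in the next lemma plays the role of a Gauduchon metric.

\begin{lemma}\label{mean}
There is a unique smooth positive probability measure $\nu$ on $M$ with $\int_MPu\,d\nu=0$ for all $u$. Moreover, if $u\geq0$ is smooth and $Pu\geq-A$ for a constant $A\geq0$, then for every $t>0$,
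$$\sup_Mu\leq C_t\|u\|_{L^1}+2A/t.$$
\end{lemma}

\begin{proof}
By (c) and (d), the kernel of $P$ consists of the constants, and its range is the annihilator of one smooth density $\nu$. The range contains no positive function, so $\nu$ does not change sign. The strong maximum principle for the adjoint of $P$ shows that $\nu$ has no zeros.

The operator $t-P$ is injective, hence invertible. Solve $(t-P)w=tu$. The maximum principle gives $u\leq w+A/t$. For large $p$, we have $\sup w\leq C\|u\|_{L^p}\leq\frac12\sup u+C\|u\|_{L^1}$, with constants depending on $t$.
\end{proof}

Integrals over $M$ are taken against $\nu$. The \emph{degree} $\deg E=\int\Tr K_h$ does not depend on $h$. The constant $\mu$ in the definition above must be the \emph{slope} $\mu(E)=\deg E/r$.

\begin{definition}
A \emph{weak CR subbundle} $V$ of rank $k$ is a measurable field of $k$-dimensional subspaces of $E$ whose orthogonal projection $\pi$ lies in $S^{1,2}$ and satisfies $(1-\pi)\db_b\pi=0$. It is \emph{invariant} if, in addition, $D_T\pi\in L^2$ and $(1-\pi)D_T\pi=0$. We put
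$$d_h(V)=\int_M\big(\Tr(\pi K_h)-|\db_b\pi|^2\big).$$
\end{definition}

The projection for the metric $hf$ is $\pi'=(\pi f\pi+1-\pi)^{-1}\pi f$, and $\pi'=\pi\pi'$. So neither condition depends on $h$.

Let $\cA$ be the algebra $S^{1,2}\cap L^\infty(\End E)$, and put $\langle u,\eta\rangle=\int\Tr(u\eta)$. For $u\in\cA$, one integration by parts defines the second horizontal derivatives of $u$ as functionals on $\cA$, continuous for the $S^{1,2}$ norm. By \eqref{K}, the same holds for $D_Tu$ and $\cP u$. Functionals are multiplied by elements of $\cA$ by transposition, and the Leibniz rule remains valid. For example,
$$\langle D_T(uv),\eta\rangle=\langle D_Tu,v\eta\rangle+\langle D_Tv,\eta u\rangle.$$
In particular, if $\pi\in\cA$ is a projection, the diagonal blocks of $D_T\pi$ and $D_T^*\pi$ vanish.

\begin{proposition}\label{var}
Let $V$ be a weak CR subbundle, with projections $\pi,\pi'$ for two smooth metrics $h,h'$. Then
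$$d_{h'}(V)-d_h(V)=-\operatorname{Im}\langle D_T\pi,\pi'-\pi\rangle.$$
In particular, if $V$ is invariant, then $\deg V:=d_h(V)$ does not depend on $h$.
\end{proposition}

\begin{proof}
We differentiate along a smooth path of metrics. With $\eta=h^{-1}\dot h$,
$$\dot\pi=\pi\eta(1-\pi),\qquad \dot K=-\cP\eta,\qquad \dot\nabla_j=\nabla_j\eta.$$
Put $B=\nabla_{\bar j}\pi$, so that $B=\pi B(1-\pi)$ and $B^*=\nabla_j\pi$. Summation over $j$ is understood. The derivative of $|\db_b\pi|^2=\Tr(\nabla_{\bar j}\pi\nabla_j\pi)$ is the sum of the three terms
\begin{gather*}
\Tr(B^*\nabla_{\bar j}\dot\pi)=\Tr\big(\eta(B^*B-BB^*)\big)+\Tr(B^*\nabla_{\bar j}\eta),\\
\Tr(B\nabla_j\dot\pi)=0,\qquad \Tr(B[\nabla_j\eta,\pi])=\Tr(B\nabla_j\eta).
\end{gather*}
Since $\int P\,\Tr(\pi\eta)=0$, formula \eqref{prod} gives
$$\frac{d}{dt}d_h(V)=\big\langle(1-\pi)K\pi-B^*B+BB^*+\cP\pi,\ \eta\big\rangle.$$
Now differentiate $B^*=(1-\pi)B^*\pi$ and $B=\pi B(1-\pi)$. The first expression in \eqref{cP} then gives all blocks of $\cP\pi$ except $(1-\pi)(\cP\pi)\pi$, and the second expression gives that block. The result is
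$$\cP\pi=B^*B-BB^*-(1-\pi)K\pi+\beta+\beta^*,\qquad\beta=\tfrac{\ii}{2}(1-\pi)(D_T\pi)\pi.$$
Hence $\frac{d}{dt}d_h(V)=2\operatorname{Re}\langle\beta,\eta\rangle=-\operatorname{Im}\langle D_T\pi,\dot\pi\rangle$.

If $\gamma,\gamma'\in\cA$ both map $E$ into $V$ and vanish on $V$, then
$$\langle D_T\gamma',\gamma\rangle=\langle D_T(\pi\gamma'),\gamma\rangle=\langle D_T\pi,\gamma'\gamma\rangle+\langle D_T\gamma',\gamma\pi\rangle=0.$$
Both $\dot\pi_t$ and $\pi_t-\pi_0$ are of this kind. So $\langle D_T\pi_t,\dot\pi_t\rangle=\langle D_T\pi_0,\dot\pi_t\rangle$, and we integrate in $t$.
\end{proof}

\begin{corollary}\label{inv}
Let $V_1\subset\dots\subset V_{l-1}$ be weak CR subbundles, and let $\alpha_i>0$. If $\sum\alpha_id_h(V_i)$ is bounded below as $h$ runs over all smooth metrics, then every $V_i$ is invariant.
\end{corollary}

\begin{proof}
Fix $h$. Let $\pi_i$ be the projections, with $\pi_0=0$ and $\pi_l=1$, and let $p_i=\pi_i-\pi_{i-1}$. For $b<c$ and $\eta\in\cA$, put $\gamma=p_b\eta p_c$. For the metric $h((1+\gamma)\cdot,(1+\gamma)\cdot)$, the projection onto $V_i$ is $\pi_i+\gamma$ if $b\leq i<c$, and $\pi_i$ otherwise.

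Mollifying this metric gives smooth metrics whose projections converge to these in $S^{1,2}$. By Proposition \ref{var}, $-\operatorname{Im}\sum_{b\leq i<c}\alpha_i\langle D_T\pi_i,\gamma\rangle$ is bounded below. The sum is complex linear in $\eta$, so it vanishes. For $b<i<c$ we have $\langle D_Tp_i,\gamma\rangle=\langle D_Tp_i,p_i\gamma+\gamma p_i\rangle=0$. Thus the numbers $\langle D_T\pi_i,\gamma\rangle$ in the sum are all equal, and therefore zero.

Summing over $b\leq i<c$ for fixed $i$ gives $(1-\pi_i)(D_T\pi_i)\pi_i=0$. So one off-diagonal block of $\nabla_T\pi_i$ equals $-(1-\pi_i)\Phi\pi_i$, and the other is its adjoint. Hence $D_T\pi_i\in L^\infty$ and $(1-\pi_i)D_T\pi_i=0$.
\end{proof}

\begin{definition}
A $T$-bundle $E$ is \emph{stable} (respectively, \emph{semistable}) if $\deg V/\rk V<\mu(E)$ (respectively, $\leq\mu(E)$) for all invariant weak CR subbundles with $0<\rk V<r$. It is \emph{polystable} if it is a direct sum of smooth stable $T$-bundles of equal slope.
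\end{definition}

The following examples show the range of these definitions.

\begin{example}\label{ex}
(1) Let $M$ be strictly pseudoconvex, with a contact form, its Levi metric $g$ and its Reeb field $\xi$. Take $\mathcal{N}=\mathbb{R}\xi$. Then $T=n\xi$, the operator $P$ is a multiple of the sub-Laplacian, and $\nu$ is the normalized contact volume.

If $M$ is Sasakian, the holomorphic bundles of \cite{BS,BH} are $T$-bundles. In a foliated chart and frame, an invariant weak CR subbundle descends to a weakly holomorphic subbundle on the leaf space, so it is coherent by \cite{UY}. Suppose that $E$ is stable and has some metric invariant under the Reeb flow. By the uniqueness in Theorem \ref{main}, the flow multiplies the Hermitian--Einstein metric by $e^{ct}$, and comparison with the invariant metric forces $c=0$. We thus recover the Sasakian existence theorems of \cite{BS,BH}.

(2) The existence of $g$ with $T=0$ is the trace condition in the definition of essential pseudoconcavity \cite{HN}. It holds for complex manifolds, where Theorem \ref{main} is the theorem of Li and Yau \cite{LY}.

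It also holds for hypersurfaces with indefinite Levi form. Choose local $(1,0)$ fields $v_\pm$ on which the Levi form has opposite signs. The trace is linear in the inverse metric $g^{-1}$, and it vanishes after adding suitable positive multiples of $v_\pm\otimes\bar v_\pm$ to $g^{-1}$. These local solutions are patched by a partition of unity. Examples are the quadrics
$$\{|z_1|^2+\dots+|z_p|^2=|z_{p+1}|^2+\dots+|z_{p+q}|^2\}\subset\mathbb{P}^{p+q-1},\qquad p,q\geq2,$$
and all their $C^2$-small smooth perturbations.
\end{example}

\section{The Hitchin--Kobayashi Correspondence}

We write $\mu=\mu(E)$.

\begin{lemma}\label{easy}
If $E$ admits approximate Hermitian--Einstein metrics, it is semistable. If it admits a Hermitian--Einstein metric, it is polystable. On a stable bundle such a metric is unique up to a constant factor.
\end{lemma}

\begin{proof}
For invariant $V$ and any $h$,
$$\deg V-\mu\,\rk V=\int\Tr\big(\pi(K_h-\mu)\big)-\|\db_b\pi\|_{L^2}^2.$$
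This proves the first claim. Suppose that $K_h=\mu$ and $\deg V=\mu\,\rk V$. Then $\nabla_H\pi=0$, so $\pi$ is smooth by (b). By \eqref{K}, $\ii\nabla_T\pi=[K_h,\pi]=0$. Invariance now says that $\Phi$ preserves $V$, hence commutes with $\pi$. So $E=V\oplus V^\perp$ is a sum of Hermitian--Einstein $T$-bundles of slope $\mu$, and we argue by induction on the rank.

If $h$ and $hf$ are both Hermitian--Einstein, integrating \eqref{trf} gives $\nabla_Hf=0$. Then \eqref{diff} gives $D_T^*f=0$, and taking adjoints gives $D_Tf=0$. The eigenspaces of $f$ therefore split $E$ as a $T$-bundle. If $E$ is stable, $f$ is a constant scalar.
\end{proof}

We turn to the converse. Take any metric $h_1$ and put $h_0=h_1\exp(K_{h_1}-\mu)$. For $h=h_0f$ and $f=e^s$, consider the equation
\begin{equation}\label{eq}
K_h-\mu+\varepsilon s=0.
\end{equation}
For $\varepsilon=1$ it is solved by $h_1$. Let $J$ be the set of $\varepsilon\in(0,1]$ for which it has a smooth solution. Norms refer to $h_0$ unless stated otherwise.

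\begin{proposition}\label{apriori}
Solutions of \eqref{eq} with $\varepsilon>0$ satisfy
$$\int\Tr s=0,\qquad\varepsilon\sup|s|\leq C,\qquad\sup|s|\leq C(1+\|s\|_{L^2}),$$
with $C$ independent of $\varepsilon$.
\end{proposition}

\begin{proof}
Integrating the trace of \eqref{eq} gives the first claim. By \eqref{key},
$$\tfrac12P|s|^2\geq\varepsilon|s|^2-|K_{h_0}-\mu|\,|s|.$$
The second claim follows at a maximum of $|s|$. The third follows from Lemma \ref{mean} applied to $|s|^2$.
\end{proof}

\begin{proposition}\label{cpt}
Let $h_m=h_0f_m$ be smooth metrics with $\log f_m$ and $K_{h_m}$ uniformly bounded. Then a subsequence of $f_m$ converges uniformly and is bounded in $S^{2,p}$ for every $p$.
\end{proposition}

\begin{proof}
Integrating \eqref{trf} bounds $f_m$ in $S^{1,2}$, so we may assume that $f_m$ converges in $L^2$. Following \cite{D1}, consider
$$\sigma=\Tr(f_m^{-1}f_{m'})+\Tr(f_{m'}^{-1}f_m)-2r,$$
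which is comparable to $|f_m-f_{m'}|^2$. By \eqref{trf} with backgrounds $h_m$ and $h_{m'}$, we have $P\sigma\geq-C$. Lemma \ref{mean} gives $\limsup_{m,m'\to\infty}\sup\sigma\leq2C/t$ for every $t$. So $f_m$ converges uniformly.

For a real horizontal field $X$, integration by parts gives
$$\int|\nabla_Xu|^{2p}\leq C\|u\|_{L^\infty}\int|\nabla_Xu|^{2p-2}\big(|\nabla_X^2u|+|\nabla_Xu|\big).$$
By H\"older's inequality, $\|\nabla_Hu\|_{L^{2p}}^2\leq C\|u\|_{L^\infty}\|u\|_{S^{2,p}}$. By \eqref{diff}, $|\cP f_m|\leq C(1+|\nabla_Hf_m|^2)$. Apply (b) to $u=f_m-f_{m'}$ with $m'$ fixed. This gives
$$\|u\|_{S^{2,p}}\leq C_{m'}+C\|u\|_{L^\infty}\|u\|_{S^{2,p}},$$
with $C$ independent of $m$ and $m'$. For large $m'$ and $m\geq m'$, the last term can be absorbed.
\end{proof}

\begin{proposition}\label{J}
We have $J=(0,1]$. If $\|s\|_{L^2}$ stays bounded along a sequence of solutions with $\varepsilon\to0$, then $E$ admits a Hermitian--Einstein metric.
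\end{proposition}

\begin{proof}
Fix a large $p$. Any positive solution $f\in S^{2,p}$ of \eqref{eq}, with $\varepsilon\geq0$, is smooth. Indeed, by \eqref{diff}, $\cP f$ is a smooth function of the point, of $f$ and of $\nabla_Hf$, and $\nabla_Hf$ is continuous. So $f\in S^{2,q}$ for all $q$. If $f\in S^{k+1,q}$ for all $q$, then $\cP f\in S^{k,q}$ for all $q$, and (b) gains one derivative.

Propositions \ref{apriori} and \ref{cpt} now show that $J$ is closed in $(0,1]$, and they also give the second claim. In both cases we pass to a limit weakly in $S^{2,p}$ and strongly in $S^{1,p}$.

For openness, consider the map $f\mapsto f(K_{h_0f}-\mu+\varepsilon\log f)$, from positive self-adjoint sections in $S^{2,p}$ to self-adjoint sections in $L^p$. At a solution $h$, write a variation as $f\eta$ with $\eta$ self-adjoint for $h$. The linearization is $f(-\cP\eta+\varepsilon\eta')$. Here $\cP$ is formed with $h$, and $\eta'$ is the variation of $\log f$. In an $h$-orthonormal eigenbasis of $f$, with eigenvalues $f_a$,
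$$\eta'_{ab}=f_a\,\frac{\log f_a-\log f_b}{f_a-f_b}\,\eta_{ab}.$$
So $\Tr(\eta\eta')>0$ wherever $\eta\neq0$. If $\eta$ is in the kernel, \eqref{prod} gives
$$\int\big(|\db_b\eta|_h^2+\varepsilon\Tr(\eta\eta')\big)=0,$$
and hence $\eta=0$. By (c) the linearization is invertible, and the implicit function theorem applies.
\end{proof}

It remains to treat unbounded solutions.

\begin{proposition}\label{blow}
Let $h_m=h_0e^{s_m}$ solve \eqref{eq} with parameters $\varepsilon_m>0$. Suppose that $L_m=\|s_m\|_{L^2}\to\infty$ and $\varepsilon_mL_m\to\kappa$. Then there are $l\geq2$, invariant weak CR subbundles $0\subsetneq V_1\subsetneq\dots\subsetneq V_{l-1}\subsetneq E$ and numbers $\alpha_i>0$ such that
$$\sum_i\alpha_i(\deg V_i-\mu\,\rk V_i)\geq\kappa\geq0.$$
\end{proposition}

\begin{proof}
For any smooth metric $h$, write $h_m=h\exp(L_mu_m^h)$, and put $u_m=u_m^{h_0}$. By Proposition \ref{apriori}, $u_m$ is uniformly bounded. By the min-max principle, the ordered eigenvalues of $u_m^h$ and $u_m$ differ by $O(1/L_m)$. Integrating \eqref{key} with background $h$ gives
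\begin{multline}\label{int}
\int\Tr\big(u_m^h(K_h-\mu)\big)+\int\sum_{a,b}\psi_{L_m}(\lambda_a-\lambda_b)|(\db_bu_m^h)_{ab}|_h^2\\
=-\varepsilon_mL_m\int\Tr(u_m^hu_m),
\end{multline}
where the $\lambda_a$ are the eigenvalues of $u_m^h$. For $h=h_0$ the right side tends to $-\kappa$. For any $h$, both $u_m^h$ and $u_m$ are self-adjoint for $h_m$. So by the Cauchy--Schwarz inequality the upper limit of the right side is at most $\kappa$.

The function $\psi_L(t)$ increases with $L$. It tends to $1/|t|$ for $t<0$, and to $+\infty$ for $t\geq0$. In particular, \eqref{int} bounds $u_m^h$ in $S^{1,2}$.

Take first $h=h_0$. Along a subsequence, $u_m\to u$ almost everywhere and weakly in $S^{1,2}$, with $\|u\|_{L^2}=1$ and $\int\Tr u=0$. In \eqref{int}, replace $\psi_{L_m}$ by $\psi_L$ with $L$ fixed. The resulting quadratic form in $\db_bu_m$ has bounded coefficients which depend continuously on $u_m$. So its integral is lower semicontinuous along the sequence. Letting $m\to\infty$ and then $L\to\infty$, we find that $(\db_bu)_{ab}=0$ whenever $\lambda_a\geq\lambda_b$, and that
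\begin{equation}\label{lim}
\int\Tr\big(u(K_{h_0}-\mu)\big)+\int\sum_{\lambda_a<\lambda_b}\frac{|(\db_bu)_{ab}|^2}{\lambda_b-\lambda_a}\leq-\kappa.
\end{equation}
The real functions $\Tr u^k$ therefore have zero horizontal gradient, and they are constant because $M$ has finite type. So $u$ has constant eigenvalues $c_1<\dots<c_l$, and $l\geq2$ by the normalization of $u$.

Let $\pi_i$ be the projection onto the sum $V_i$ of the eigenspaces of $c_1,\dots,c_i$. It is a polynomial in $u$, so $\pi_i\in\cA$. The only non-zero entries of $\db_b\pi_i$ are
$$(\db_b\pi_i)_{ab}=-\frac{(\db_bu)_{ab}}{\lambda_b-\lambda_a},\qquad\lambda_a\leq c_i<\lambda_b.$$
Thus $V_i$ is a weak CR subbundle. With $\alpha_i=c_{i+1}-c_i$ we have $u=c_l-\sum\alpha_i\pi_i$, and the sum in \eqref{lim} equals $\sum\alpha_i|\db_b\pi_i|^2$. Since $\int\Tr(K_{h_0}-\mu)=0$, inequality \eqref{lim} becomes
\begin{equation}\label{destab}
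\sum\alpha_i\big(d_{h_0}(V_i)-\mu\,\rk V_i\big)\geq\kappa.
\end{equation}

Now let $h$ be arbitrary, and fix a point where $u_m\to u$. Let $v$ be a unit vector in the span of the first $\rk V_i$ eigenvectors of $u_m^h$. Then $|v|^2_{h_m}\leq e^{L_m(c_i+o(1))}$. So the component of $v$ along the eigenvectors of $u_m$ with eigenvalues at least $c_{i+1}-o(1)$ tends to zero. Hence $u_m^h\to c_l-\sum\alpha_i\pi_i^h$ almost everywhere, where $\pi_i^h$ is the $h$-orthogonal projection onto the same $V_i$. Passing to the limit in \eqref{int} as before gives
$$\sum\alpha_i\big(d_h(V_i)-\mu\,\rk V_i\big)\geq-\kappa.$$
This bound does not depend on $h$. By Corollary \ref{inv} the $V_i$ are invariant, and \eqref{destab} is the assertion.
\end{proof}

Putting these results together, we obtain the first main theorem.

\begin{theorem}\label{main}
Let $E$ be a $T$-bundle over a compact connected CR manifold of finite type.
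\begin{enumerate}
\item $E$ admits a Hermitian--Einstein metric if and only if it is polystable. If $E$ is stable, the metric is unique up to a constant factor.
\item $E$ admits approximate Hermitian--Einstein metrics if and only if it is semistable.
\end{enumerate}
\end{theorem}

\begin{proof}
Necessity and uniqueness are Lemma \ref{easy}. For the converse, choose solutions of \eqref{eq} with $\varepsilon_m\to0$. By Proposition \ref{apriori}, we may assume that $\varepsilon_mL_m$ has a limit $\kappa$.

If $E$ is stable, Proposition \ref{blow} shows that $L_m$ is bounded, and Proposition \ref{J} gives the metric. The polystable case follows by taking direct sums. If $E$ is semistable, Proposition \ref{blow} forces $\kappa=0$. Then $|K_{h_m}-\mu|_{h_m}=\varepsilon_m|s_m|\leq C\varepsilon_m(1+L_m)\to0$.
\end{proof}

Mean curvature is additive under tensor products. It follows that tensor products of polystable $T$-bundles are polystable, and likewise for semistable ones.

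\section{The Pseudoconcave Case}

Let $M$ now be a compact connected smooth real hypersurface in a complex manifold of dimension $n+1$. We assume that its Levi form has eigenvalues of both signs at every point, and we fix $g$ with $T=0$, as in Example \ref{ex}. Let $E$ be holomorphic near $M$. For any extension of a metric $h$ or a function $u$ off $M$,
$$K_h=\sum_jF_h(Z_j,\bar Z_j),\qquad Pu=\sum_j\partial\db u(Z_j,\bar Z_j),$$
where $F_h$ is the Chern curvature. Every weak CR subbundle is invariant.

A \emph{saturated subsheaf} will mean the germ along $M$ of a coherent subsheaf $\cF\subset E$ with torsion-free quotient. It is a subbundle outside an analytic set $S$ of codimension at least two. We put $\deg\cF=\deg(\det\cF|_M)$.

\begin{proposition}\label{CW}
A saturated subsheaf $\cF$ restricts on $M\setminus S$ to a weak CR subbundle $V$, and $\deg V=\deg\cF$.
\end{proposition}

\begin{proof}
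Let $k=\rk\cF$, and let $\sigma:\det\cF\to\Lambda^kE$ be the natural map, which vanishes exactly on $S$. Choose smooth metrics $h$ on $E$ and $h'$ on $\det\cF$, and put $w=\log|\sigma|^2$. On $M\setminus S$, the Gauss--Codazzi formula gives
$$Pw=K_{h'}-\Tr(\pi K_h)+|\db_b\pi|^2\geq-C.$$
Since $S$ is analytic of codimension at least two, its $t$-neighbourhood has volume $O(t^4)$ near $M$. Thickening in the normal direction shows that this neighbourhood meets $M$ in a set of measure $O(t^3)$.

Choose $0\leq\chi_t\leq1$ vanishing within distance $t$ of $S$ and equal to $1$ beyond distance $2t$, with derivatives of order $j$ bounded by $Ct^{-j}$. By the \L ojasiewicz inequality, $|w|\leq C|\log t|$ where $\chi_t$ is not locally constant. The $\nu$-adjoint $P^\dagger$ annihilates constants, so
$$\int\chi_tPw=\int wP^\dagger\chi_t=O(t|\log t|).$$
By Fatou's lemma $Pw$ is integrable, and by dominated convergence its integral is zero. This gives $\db_b\pi\in L^2$ and the formula for the degree. Finally, $\pi$ is bounded and $\int|d\chi_t|\to0$. So the horizontal derivatives of $\pi$ as a distribution are its pointwise ones.
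\end{proof}

For the converse we need a version of Lewy's extension theorem \cite{Le} for subbundles of finite energy. For CR-meromorphic maps, which are $C^1$ off a thin closed set, see \cite{MP}. Our subbundles have no such regularity a priori.

We will use Donaldson's theorem \cite[Theorem 1]{D2}: for a holomorphic bundle over a compact K\"ahler manifold with non-empty boundary, every smooth metric on the boundary extends to a metric with $\Lambda F=0$ which is smooth up to the boundary. We write $d^c=\frac{\ii}{2}(\db-\partial)$, so that $dd^c=\ii\partial\db$.

\begin{lemma}\label{BC}
Let $h=e^s$ be a smooth metric on a trivial holomorphic bundle, with curvature $F$. Put $\Psi(t)=(e^t-1-t)/t^2$ and
$$Q(s)=\ii\sum_{a,b}\Psi(\lambda_a-\lambda_b)\,\overline{(\db s)_{ab}}\wedge(\db s)_{ab}.$$
Then $Q(s)$ is a smooth semipositive $(1,1)$-form, and $dd^cQ(s)=\frac12\Tr(F\wedge F)$.
\end{lemma}

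\begin{proof}
Put $A_t=e^{-ts}\partial e^{ts}$ and $F_t=\db A_t$. As in the proof of \eqref{key},
$$Q(s)=\ii\int_0^1\Tr(A_t\wedge\db s)\,dt,\qquad \Tr(sF_t)=\tfrac t2\db\partial|s|^2+\Tr(A_t\wedge\db s).$$
Now integrate the Bott--Chern formula $\frac{d}{dt}\Tr(F_t\wedge F_t)=2\db\partial\,\Tr(sF_t)$ over $[0,1]$.
\end{proof}

\begin{proposition}\label{lewy}
Let $\{\rho=0\}$ be a smooth real hypersurface through $0\in\mathbb{C}^{n+1}$, and suppose that the Levi form of $\rho$ at $0$ has a positive eigenvalue. Let $\pi$ be the projection of a weak CR subbundle of rank $k$ of the trivial bundle $\mathbb{C}^r$, with its flat metric. Then for a small ball $B$ about $0$, there is an orthogonal projection $p\in W^{1,2}(B\cap\{\rho<0\})$ with $(1-p)\db p=0$ whose trace on the hypersurface is $\pi$.
\end{proposition}

\begin{proof}
\emph{Step 1: a domain and a weight.} Multiply $\rho$ by a positive function and make a quadratic holomorphic change of coordinates. This gives coordinates $x=(\zeta,z,w)\in\mathbb{C}\times\mathbb{C}^{n-1}\times\mathbb{C}$ in which
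$$\rho=-\operatorname{Re}w+|\zeta|^2+\sum_j\epsilon_j|z_j|^2+|w|^2+O(|x|^3).$$
By rescaling $z$ we arrange that $|\epsilon_j|\leq1/(4n)$. Put $y=(z,w)$ and
$$\omega_\delta=dd^c(\delta|\zeta|^2+|y|^2),\qquad\tau(y)=-\operatorname{Re}w+\tfrac12|w|^2-\tfrac1{2n}|z|^2.$$
The function $\tau$ is subharmonic. For small $R$, the following hold on the closed ball of radius $2R$:
\begin{itemize}
\item $d\rho\neq0$ and $\rho_{\zeta\bar\zeta}\geq\frac12$;
\item the $(n,n)$-form $dd^c\rho\wedge\omega_0^{n-1}$ is strictly positive;
\item $\tau\leq\rho-|x|^2/(5n)$.
\end{itemize}

Add to $\rho$ a large multiple of a smooth convex non-decreasing function of $|x|^2$ which vanishes exactly for $|x|\leq R$, and call the result $\rho$ again. The last two properties and the bound on $\rho_{\zeta\bar\zeta}$ persist. By Sard's theorem we can choose the multiple so that $\Omega=\{\rho<0\}$ is relatively compact in the ball of radius $2R$ and $d\rho\neq0$ on $\partial\Omega$.

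Let $\chi$ be smooth and convex, zero on $(-\infty,0]$ and positive on $(0,\infty)$. Put $\varphi=\chi(\tau+R^2/(10n))$. This is a non-negative subharmonic function of $y$ alone, with $\varphi(0)>0$. Its support meets $\overline\Omega$ only in $|x|<R$, where $\partial\Omega$ is the given hypersurface.

Let $L$ be large. Put $\delta=1/L$ and $\Theta=\omega_\delta^{n-1}$. Constants below are independent of $L$. For $(0,1)$-forms $\beta$, define
$$\|\beta\|^2=\int_\Omega\ii\bar\beta\wedge\beta\wedge dd^c\rho\wedge\Theta.$$
This norm is uniformly equivalent to the $L^2$ norm. For a real $(1,1)$-form $Q$, Stokes' theorem gives
\begin{equation}\label{green}
\int_\Omega Q\wedge dd^c\rho\wedge\Theta+\int_\Omega(-\rho)\,dd^cQ\wedge\Theta=\int_{\partial\Omega}Q\wedge d^c\rho\wedge\Theta.
\end{equation}
For $Q=\ii\bar\beta\wedge\beta$, the boundary term depends only on the restriction of $\beta$ to $T^{0,1}\partial\Omega$.

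Take $Q=\ii\partial\varphi\wedge\db\varphi$, so that $dd^cQ=-(dd^c\varphi)^2$. Since $\varphi$ depends only on $y\in\mathbb{C}^n$, we have $(dd^c\varphi)^2\wedge\omega_0^{n-1}=0$. Therefore
\begin{equation}\label{scalar}
\int_{\partial\Omega}\ii\partial\varphi\wedge\db\varphi\wedge d^c\rho\wedge\Theta=\|\db\varphi\|^2+O(\delta).
\end{equation}

\emph{Step 2: an upper bound for the energy.} Consider the boundary value $-L\varphi\pi$. Its $\db_b$-derivative is $-L(\db_b\varphi)\pi-L\varphi\,\db_b\pi$. Because $\db_b\pi=\pi(\db_b\pi)(1-\pi)$, these two terms enter $Q$ with the weights $\Psi(0)=\frac12$ and $\Psi(-L\varphi)\leq1/(L\varphi)$. By \eqref{scalar},
\begin{equation}\label{bdry}
\int_{\partial\Omega}Q(-L\varphi\pi)\wedge d^c\rho\wedge\Theta\leq\tfrac k2L^2\|\db\varphi\|^2+CL.
\end{equation}

By mollification, choose smooth $\pi_L$ with $0\leq\pi_L\leq1$ and $\Tr\pi_L=k$. We take it so close to $\pi$ in $S^{1,2}$ near the support of $\varphi$ that $\|\varphi(\pi_L-\pi)\|_{L^2}\leq L^{-2}$, and that replacing $\pi$ by $\pi_L$ changes the left side of \eqref{bdry} by at most $1$.

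By Donaldson's theorem, there is a smooth metric $h=e^s$ on $\overline\Omega$ with $\Lambda_{\omega_\delta}F=0$ and $s=-L\varphi\pi_L$ on $\partial\Omega$. As $F$ is primitive, $\Tr(F\wedge F)\wedge\Theta\geq0$ \cite{Ko}. Lemma \ref{BC}, \eqref{green} and \eqref{bdry} give
\begin{equation}\label{upper}
\mathcal{E}:=\int_\Omega Q(s)\wedge dd^c\rho\wedge\Theta\leq\tfrac k2L^2\|\db\varphi\|^2+CL.
\end{equation}

\emph{Step 3: pointwise bounds.} Let $\Delta=\delta^{-1}\partial_\zeta\partial_{\bar\zeta}+\sum\partial_{y_j}\partial_{\bar y_j}$ be the Laplacian of $\omega_\delta$. We have $0\leq\Delta\varphi\leq C$ and $\Delta\rho\geq1/(4\delta)$. So $\varphi-C'\delta\rho$ is $\Delta$-superharmonic for a suitable constant $C'$.

Since $\Lambda_{\omega_\delta}F=0$, the function $\Tr s$ is $\Delta$-harmonic. For every constant vector $e\neq0$, the functions $\log(e^*he)$ and $\log(e^*h^{-1}e)$ are $\Delta$-subharmonic. The maximum principle and $L\delta=1$ give
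\begin{equation}\label{point}
-L\varphi-C\leq s\leq0,\qquad|\Tr s+kL\varphi|\leq C.
\end{equation}

\emph{Step 4: a matching lower bound.} Let $\ell=\lambda_1+\dots+\lambda_k$ be the sum of the $k$ lowest eigenvalues of $s$, and put $v=\ell+kL\varphi$. These functions are Lipschitz. By \eqref{point}, $-C\leq v\leq CL$. By the choice of $\pi_L$, we have $\|v\|_{L^1(\partial\Omega)}\leq C$.

The form $dd^c\varphi\wedge dd^c\rho\wedge\omega_0^{n-1}$ is a positive multiple of $\rho_{\zeta\bar\zeta}\Delta\varphi$ times the volume form, so it is non-negative. Replacing $\omega_0^{n-1}$ by $\Theta$ changes it by $O(\delta)$. Hence
\begin{multline*}
\int_\Omega dv\wedge d^c\varphi\wedge dd^c\rho\wedge\Theta\\
=\int_{\partial\Omega}v\,d^c\varphi\wedge dd^c\rho\wedge\Theta-\int_\Omega v\,dd^c\varphi\wedge dd^c\rho\wedge\Theta\leq C.
\end{multline*}
The left side is the real inner product of $\db v$ and $\db\varphi$. Expanding $\ell=v-kL\varphi$, we get
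\begin{equation}\label{lower}
\|\db\ell\|^2\geq k^2L^2\|\db\varphi\|^2+\|\db v\|^2-CL.
\end{equation}

The function $\ell$ is the minimum of the trace of $s$ over $k$-planes. So $\db\ell=\sum_{a\leq k}(\db s)_{aa}$ wherever $\ell$ is differentiable. The terms $(a,a)$ with $a\leq k$ therefore contribute at least $\|\db\ell\|^2/(2k)$ to $\mathcal{E}$. Let $\sum'$ denote the sum over all other pairs $(a,b)$. Comparing \eqref{upper} with \eqref{lower}, the terms of order $L^2$ cancel, and
\begin{equation}\label{excess}
\|\db v\|^2+\int_\Omega{\sum}'\,\Psi(\lambda_a-\lambda_b)|(\db s)_{ab}|^2\leq CL.
\end{equation}

\emph{Step 5: the limit.} Put $u_L=s/L$. By \eqref{point}, all the weights $\Psi(\lambda_a-\lambda_b)$ are at least $1/(CL)$. Together with \eqref{upper} and \eqref{excess}, this bounds $u_L$ in $W^{1,2}(\Omega)$. Along a sequence $L\to\infty$, it converges weakly and almost everywhere to some $u$, whose trace is $-\varphi\pi$.

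By \eqref{excess} and the Poincar\'e inequality with boundary term, $v/L\to0$ in $L^2$. So the eigenvalues of $u$ lie in $[-\varphi,0]$, the lowest $k$ of them have sum $-k\varphi$, and $\Tr u=-k\varphi$. This forces $u=-\varphi p$, where $p$ is a projection of rank $k$ on $\{\varphi>0\}$. Near $0$, the projection $p=-u/\varphi$ lies in $W^{1,2}$ and has trace $\pi$.

Let $p_L$ be a measurable choice of the projection onto the first $k$ eigenvectors of $s$. Then $p_L\to p$ almost everywhere on $\{\varphi>0\}$. Since $\Psi\geq\frac12$ on $[0,\infty)$, inequality \eqref{excess} gives
$$\int_\Omega|(1-p_L)(\db u_L)p_L|^2\leq C/L.$$
In the limit $(1-p)(\db u)p=0$, that is, $(1-p)\db p=0$.
\end{proof}

\begin{corollary}\label{reg}
Every weak CR subbundle of $E|_M$ is the restriction of a saturated subsheaf.
\end{corollary}

\begin{proof}
Near a point of $M$, trivialize $E$ and apply Proposition \ref{lewy} to both $\rho$ and $-\rho$. The two projections have the same trace. So together they define a $W^{1,2}$ projection $p$ on a ball, with $(1-p)\db p=0$.

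We apply the regularity theorem of Uhlenbeck and Yau \cite{UY,Po}, which is local. It says that such a $p$ is smooth outside an analytic set of codimension at least two, and is there the projection onto a saturated coherent subsheaf. Taking traces, this subsheaf agrees with the given subbundle almost everywhere on $M$.

Two saturated subsheaves which agree almost everywhere on an open piece of $M$ have the same germs along it. So the local subsheaves glue on a neighbourhood of $M$.
\end{proof}

Call $E$ \emph{stable near $M$} if $\deg\cF/\rk\cF<\mu(E)$ for all saturated subsheaves with $0<\rk\cF<r$. Call it \emph{polystable near $M$} if, on some neighbourhood of $M$, it is a holomorphic direct sum of such bundles of equal slope. We arrive at the second main theorem.

\begin{theorem}\label{concave}
Let $M$ be a compact connected real hypersurface with everywhere indefinite Levi form, and let $g$ make the Levi form trace-free. Let $E$ be a holomorphic bundle near $M$. Then $E|_M$ admits a metric $h$ with $\sum_jF_h(Z_j,\bar Z_j)=\mu(E)\,\Id$ if and only if $E$ is polystable near $M$.
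\end{theorem}

\begin{proof}
By Proposition \ref{CW} and Corollary \ref{reg}, $E$ is stable near $M$ exactly when $E|_M$ is stable. By Lewy's theorem \cite{Le}, applied on both sides, a smooth CR idempotent of $E|_M$ extends to a holomorphic idempotent near $M$. So the two notions of polystability agree as well. Now apply Theorem \ref{main}.
\end{proof}

\begin{corollary}\label{proj}
Let $M\subset\mathbb{P}^{n+1}$ and $g$ be as in Theorem \ref{concave}. A vector bundle $E$ on $\mathbb{P}^{n+1}$ is slope stable if and only if it is stable near $M$. In that case $E|_M$ has a Hermitian--Einstein metric, unique up to a constant factor.
\end{corollary}

\begin{proof}
Consider a meromorphic function on a connected neighbourhood of $M$. Its domain of existence is an unramified locally pseudoconvex domain over $\mathbb{P}^{n+1}$. By the theorem of Fujita and Takeuchi \cite{Fu,Tk}, such a domain is either Stein or $\mathbb{P}^{n+1}$ itself. It cannot be Stein, because a strictly plurisubharmonic function $u$ would satisfy $Pu>0$ on all of $M$. So the function is rational.

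Apply this to the ratios of the Pl\"ucker coordinates of a saturated subsheaf, taken in a rational frame of $E$. It follows that the subsheaf extends to a saturated subsheaf on $\mathbb{P}^{n+1}$. Finally, $\deg(\mathcal{O}(1)|_M)>0$, so degrees along $M$ are a fixed positive multiple of the usual ones.
\end{proof}

\end{document}
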